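# BIC consistently estimates the number of states of a hidden Markov model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bayesian information criterion (BIC) is strongly consistent for the order of a hidden Markov model (HMM). The result covers all ergodic HMMs on a finite alphabet, and those with emissions in a compact exponential family. It needs no upper bound on the order, no lower bound on transition probabilities, and no identifiability assumption. We also show that the maximized log-likelihood ratio of an overfitted HMM is almost surely $O(\log\log n)$. This order is optimal.

## 1. The problem and the results

Let $(f_\gamma)_{\gamma\in\Gamma}$ be probability densities with respect to a $\sigma$-finite measure on a standard Borel space, with $\Gamma\subset\mathbb R^q$ compact. A $k$-state HMM has parameter $\theta=(Q,\gamma_1,\dots,\gamma_k)\in\Theta_k$, where $Q$ is any stochastic $k\times k$ matrix. Put
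$$M_\theta(x)=\operatorname{diag}(f_{\gamma_i}(x))\,Q,\qquad M_\theta(v)=M_\theta(x_1)\cdots M_\theta(x_n)\quad\text{for a word }v=x_1\cdots x_n,$$
$$\hat p_k(v)=\sup_{\theta,\nu}\nu M_\theta(v)\mathbf 1,\qquad \bar p_\theta(v)=k^{-1}\mathbf 1^{\mathsf T}M_\theta(v)\mathbf 1 .$$
Here $\nu$ ranges over initial laws, so $\hat p_k\le k\sup_\theta\bar p_\theta$.

The data $X_1,X_2,\dots$ come from a stationary ergodic HMM with law $P^*$ and densities $p^*$. Its *order* $k_0$ is the least number of states in a stationary representation with emissions in the family. By ergodicity, a minimal representation has an irreducible transition matrix $Q^*$, which may be periodic. BIC maximizes
$$\log\hat p_k(X_1^n)-\tfrac12d_k\log n,\qquad d_k=k(k-1)+kq. \tag{1}$$

We assume throughout:

**(H)** The map $\gamma\mapsto f_\gamma(x)$ extends holomorphically to a fixed complex neighbourhood of $\Gamma$, measurably in $x$, and $\int|f_\gamma|$ is bounded there.

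This holds in the following two cases.

* **(F)** The family consists of all distributions on an alphabet of $q+1\ge2$ letters.
* **(E)** The family $f_\gamma(x)=e^{\gamma\cdot T(x)-\Lambda(\gamma)}$ is a minimal exponential family, and $\Gamma$ lies in the interior of the natural parameter space. Examples are Poisson emissions and Gaussian emissions with unknown mean and covariance.

### Previous results

Csiszár and Shields [5] proved consistency of BIC for Markov chains, and van Handel [14] studied smaller penalties there. Gassiat and van Handel [13] treated independent mixtures. They record that for HMMs "consistency of BIC (even with a prior bound on the order) remains unknown"; see also [2, Ch. 15] and [12]. Overfitted HMMs contain nearly reducible chains that imitate the truth, and the likelihood ratio statistic is unbounded even for one state against two [11].

The best general results for penalized maximum likelihood are due to Gassiat and Boucheron [10] for finite alphabets, following [7, 20], and to Chambaz, Garivier and Gassiat [3] for Gaussian and Poisson emissions. They bound the log-likelihood ratio by $O(\log n)$ and use penalties of order $k^3\log n$, heavier than BIC.

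Other consistent procedures use marginal pseudo-likelihoods [9], posteriors that penalize or exclude slow mixing [12, 4], or least-squares and spectral methods [19]. The BIC theorem of [23] concerns regular identifiable models and explicitly excludes selection of the number of states.

### New results

**Theorem A.** *In cases (F) and (E), almost surely, for all large $n$, the order $k_0$ is the unique maximizer of (1) over all $k\ge1$.*

**Theorem B.** *Assume (H) and fix $k$. There is a constant $C$ such that, for every large $n$, some deterministic set $\mathcal N_n\subset\Theta_k$ of at most $(\log n)^C$ points satisfies*
$$P^*\Big(\hat p_k(X_1^t)\le k\sum_{\theta\in\mathcal N_n}\bar p_\theta(X_1^t)+p^*(X_1^t)\ \text{ for all }t\le n\Big)\ge1-n^{-2}. \tag{2}$$
*Consequently, for a constant $C'$, almost surely for all large $n$,*
$$\log\hat p_k(X_1^n)-\log p^*(X_1^n)\le C'\log\log n. \tag{3}$$

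**Corollary C.** *Assume (H), and restrict $k$ to a fixed range $1\le k\le K$ with $K\ge k_0$. Penalized maximum likelihood is strongly consistent whenever $\operatorname{pen}(n,k)=o(n)$ and*
$$\frac{\operatorname{pen}(n,k+1)-\operatorname{pen}(n,k)}{\log\log n}\to\infty\quad\text{for each }k<K.$$
*Increments $c\log\log n$ with $c<1$ fail already for a fair coin.*

The constants in Theorem B depend on $k$, the family and $P^*$, and are not explicit. The results also hold if the likelihood uses a stationary or uniform initial law. Such a choice only decreases $\hat p_k$, and it keeps $\hat p_{k_0}\ge p^*/k_0$.

### Method

Like Foygel and Drton [8], we compare maximized and marginal likelihoods uniformly over a growing family of models, and transfer consistency between them. They pass from an information criterion to Bayes in sparse regression. We pass from Bayes to the criterion.

For fixed $k$, the comparison is (2). As in the extended BIC, its price is the logarithm of the number of pieces in the family. The Hessian bounds of [8] fail here; we prove (2) with a structure theorem for products of nonnegative matrices (§3) and an analytic continuation argument (§§4–5). For large $k$, we combine a uniform Laplace inequality with a bound on the prior mass of parameters that can imitate the truth (§7).

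## 2. Critical scales

In §§2–5, $k$ is fixed. Positive constants $c,C$ may change from line to line and never depend on $\theta$, on word lengths, or on $n$. Unlabelled norms are Euclidean or operator norms, and $\sigma_s$ denotes the $s$th singular value.

We adjoin the true model as a direct summand:
$$M=M_\theta\oplus M^*,\qquad Q=Q_\theta\oplus Q^*,\qquad N=k+k_0 .$$
Let $h_0$ be the period of $Q^*$, and put $h=h_0N!$ and $L_j=h2^j$. Let $\mu$ be the stationary law of $(Q^*)^{h_0}$ on one cyclic class, viewed as a row vector in $\mathbb R^N$. Write $P$, $E$ and $p$ for the true HMM started from $\mu$, and set
$$G(v)=M(v)/p(v).$$

Subwords begin and end at multiples of $h$ unless stated otherwise. Under $P$ each has density $p$. Since $(Q^*)^h$ is primitive on the support of $\mu$, there is $C_0\ge1$ with the following properties.

* We have $p(vv')\le C_0^2p(v)p(v')$.
* Subwords $a,b$ separated by a gap $g$ have joint density $\chi(a,b)p(a)p(b)$, where $\chi\le C_0^2$ and $|\chi-1|\le Ce^{-cg}$.

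Also $\mu G(v)\mathbf 1=1$, and $EG(v)\le Q^{|v|}$ entrywise. For consecutive subwords,
$$G(v_1\cdots v_m)=r\,G(v_1)\cdots G(v_m),\qquad r=\frac{\prod_ip(v_i)}{p(v_1\cdots v_m)},\qquad Er\le1. \tag{4}$$

For $1\le s\le N$, define through exterior powers
$$\varphi_s(t)=E\|{\wedge^s}G(X_1^t)\|^{1/(2s)}=\int p(v)^{1/2}\|{\wedge^s}M(v)\|^{1/(2s)}\,dv .$$
The function $C_0\varphi_s$ is submultiplicative. Let $j_s$ be the least $j\ge0$ with $C_0\varphi_s(L_j)\le1/e$, or $\infty$ if there is none. Then
$$\varphi_s(L_j)\le\exp(-2^{j-j_s})\qquad(j\ge j_s). \tag{5}$$
Since $\|G\|\ge N^{-1/2}$, we have $j_1=\infty$.

For each eigenvalue $\lambda$ of $Q$, let $j_\lambda$ be the least $j\ge0$ with $|\lambda|^{L_j}\le1/e$. The *critical indices* of $\theta$ are $0$ and the finite numbers among the $j_s$ and $j_\lambda$. There are at most $2N+1$ of them.

## 3. Structure away from the critical scales

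Far from the critical indices, the two ends of a long word determine its matrix up to finitely many choices. The choices are needed because the middle of the word can permute hidden states, as in Kaijser's example [17]. The result is a quantitative relative of the structure theory of compact semigroups of nonnegative matrices [15].

We use a large parameter $R$ and the following terms.

* An event has *high probability* if it fails with probability at most $CR^{-c}$.
* A random variable $\xi$ is *tight* if $P(\|\xi\|>t)\le C(t^{-c}+R^{-c})$ for all $t\ge1$.
* We write $\xi\approx\xi'$ if $\|\xi-\xi'\|\le CR^{-c}$ with high probability.

Three rules will be used.

**(R1)** Sums and products of tight variables are tight. Relations $\approx$ may be added, and multiplied by tight variables. All matrices $G(v)$ and all factors $r$ in (4) are tight.

**(R2)** Suppose $\xi(y)\approx0$ for each $y$ in the unit ball of $\mathbb R^N$, with common constants, and $\xi$ has a tight Lipschitz constant. Then $\sup_y\|\xi(y)\|\approx0$. To see this, take a union bound over a net of mesh $R^{-c'}$ with $c'$ small.

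**(R3)** Let $F,g$ be fixed continuous semialgebraic functions on a closed semialgebraic set, with $g=0$ wherever $F=0$. If $\xi$ is tight, lies in that set with high probability, and $F(\xi)\approx0$, then $g(\xi)\approx0$. This follows from the Łojasiewicz inequality $|g(x)|^m\le C|F(x)|(1+\|x\|)^{C}$, valid for some $m$ and $C$ [1, §2.6].

Let $\mathcal D$ be the finite set of diagonal $N\times N$ matrices with entries in $\{0,1,\dots,N\}$. Let $e_1,\dots,e_N$ be the standard basis.

**Lemma 1.** *There is $c_1\in(0,1/4]$ such that the following holds for all large integers $\rho$. Suppose every critical index of $\theta$ is at distance at least $\rho$ from $j\ge0$. Put*
$$R=2^\rho,\qquad i=j-\lceil c_1\rho\rceil,\qquad \ell=L_i,\qquad L=L_j,$$
*and write $X_1^L=awb$ with $|a|=|b|=\ell$. Then $Q^L\approx Q^\ell$, and for each column $o$,*
$$\min_{D\in\mathcal D}\big\|\big(G(awb)-G(a)DQ^\ell G(b)\big)e_o\big\|\approx0 .$$

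**Proof.**

*Step 1: the transition matrix.* Each eigenvalue of $Q$ satisfies either $|\lambda|^\ell\le e^{-\sqrt R}$ or $|\lambda|^\ell\ge e^{-2/R}$.

If all eigenvalues of a stochastic $N\times N$ matrix have modulus $0$ or $1$, then its $N!$th power is idempotent. Indeed, those of modulus one are semisimple roots of unity of order at most $N$.

Apply the Łojasiewicz inequality to $Q^{\ell/N!}$, with $F$ the sum of $|\lambda|(1-|\lambda|)$ over its eigenvalues. This gives an idempotent stochastic matrix $\Pi$ with $\|Q^\ell-\Pi\|\le CR^{-c_0}$, where $c_0$ depends only on $N$. Take $c_1=\min(1/4,c_0/2)$. Since $L/\ell\le2R^{c_1}$, telescoping gives
$$Q^{t\ell}\approx\Pi\qquad(1\le t\le L/\ell). \tag{6}$$

Let $S_0$ be the set of transient states of $\Pi$, and let $S_1,S_2,\dots$ be its closed classes. The columns of $\Pi$ in $S_0$ vanish. For $m\ge1$, all rows in $S_m$ equal a probability vector $\pi_m$ supported on $S_m$.

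Let $D_m$ be the coordinate projection onto $S_m$. For $v\in\{a,wb,awb\}$, (6) and Markov's inequality give $G(v)D_0\approx0$ and $D_mG(v)\approx D_mG(v)D_m$ for $m\ge1$. Put
$$K=M(wb)\,p(a)/p(awb).$$
Then $G(awb)=G(a)K$. Moreover, $K$ is a tight scalar multiple of $G(wb)$, and $K=HG(b)$ for a tight matrix $H\ge0$. Therefore
$$G(a)KD_0\approx0,\qquad G(a)KD_m\approx G(a)D_mK\quad(m\ge1). \tag{7}$$

*Step 2: the rank.* Let $s\ge1$ be the largest index with $j_s>j$. With the convention $\sigma_{N+1}=0$, (5) gives
$$\sigma_{s+1}(G(a))\approx0,\qquad\sigma_{s+1}(G(b))\approx0. \tag{8}$$
Put $T=RL/2$. Then $\varphi_s(T)\ge c$, whereas $E\|G(X_1^T)\|\le N$. By the Paley–Zygmund inequality, the event $\mathcal S=\{\|{\wedge^s}G(X_1^T)\|\ge c\}$ has probability at least $c$, for a suitable $c$.

Cut $X_1^T$ into $R/2$ windows of length $L$. Choose one uniformly and independently, and write $X_1^T=u\,awb\,u'$. The chosen window has the same law as $X_1^L$.

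By mixing, the fraction of windows lying in any given measurable set has variance at most $C/R$. By Cauchy–Schwarz, conditioning on $\mathcal S$ therefore changes the law of the chosen window by at most $CR^{-1/2}$ in total variation. So tightness and $\approx$ statements *about the window alone* may be proved under $P(\cdot\mid\mathcal S)$. Conversely, every tightness or $\approx$ statement valid under $P$ remains valid given $\mathcal S$.

Work given $\mathcal S$, and put $A=G(ua)$. By (4), submultiplicativity of exterior powers, and $\sigma_s(G)\ge\|{\wedge^s}G\|/\|G\|^{s-1}$, the variables
$$1/\sigma_s(A),\qquad1/\sigma_s(G(a)),\qquad1/\sigma_s(G(awb)) \tag{9}$$
are tight. The last two are thus also tight under $P$.

Write $A=rG(u)G(a)$. Let $G_0$ be a best rank-$s$ approximation of $G(a)$, and put $A_0=rG(u)G_0\approx A$. With high probability $A_0$ has the same row space as $G_0$, and its pseudoinverse $A_0^+$ is tight. Hence, given $\mathcal S$,
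$$G(a)\approx\Xi A,\qquad\text{with }\Xi=G_0A_0^+\text{ tight}. \tag{10}$$

*Step 3: there is no cancellation.* We claim that under $P$, uniformly over row vectors $\|y\|\le1$,
$$\|yG(a)K\|_1\approx\|yG(a)\|_1,\qquad |yG(a)|\,K\approx|yG(a)K|, \tag{11}$$
where absolute values are taken entrywise.

Fix $y$. Under $P$, the process $Y_t=\|yG(X_1^t)\|_1$ is a nonnegative supermartingale with $Y_0\le\sqrt N$. In a given window, let $t$ and $t'$ be the endpoints of $a$ and $b$, and put
$$K'=M(wb)\,p(ua)/p(uawb),\qquad Z=|yA|K'\mathbf 1 .$$
Then $Y_{t'}\le Z$ and $E[Z\mid X_1^t]\le Y_t$. So $E(Z-Y_{t'})\le EY_t-EY_{t'}$. Taylor's formula for $\log(1+\cdot)$ also gives
$$E\frac{(Y_{t'}-Y_t)^2}{2(1+Y_t+Y_{t'})^2}\le E\log(1+Y_t)-E\log(1+Y_{t'}).$$
Both right-hand sides sum over the windows to at most $C$. For the random window they are therefore at most $C/R$. It follows that
$$\|yAK'\|_1\approx\|yA\|_1,\qquad|yA|K'\approx|yAK'|.$$
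By (R2) these relations hold uniformly in $y$.

Now condition on $\mathcal S$. By (10) and homogeneity, we may replace $A$ by $G(a)$. Write $K'=\zeta K$, with $\zeta$ a scalar. Taking $y=\mu$ in the first relation gives $\zeta\approx1$. This proves (11) given $\mathcal S$. Since (11) concerns only the window, it holds under $P$. From now on we work under $P$.

*Step 4: the window acts by a permutation.* Let $\mathcal A$ be the closed semialgebraic set of products $\alpha\beta$ of the following form. The matrix $\alpha\ge0$ is $N\times s$. The $s$ rows of $\beta$ are probability vectors with disjoint supports, and each is supported in a single class $S_m$ with $m\ge1$.

Suppose first that (7), (8) and (11) hold exactly and that $\sigma_s(G(a)HG(b))>0$. Then $G(a)HG(b)$ and $G(b)$ have the same $s$-dimensional row space $W$. By (11), $W$ is closed under absolute values. It is thus a vector sublattice of $\mathbb R^N$, so it has a basis of disjointly supported probability vectors. By (7), $WD_0=0$ and $WD_m\subset W$. Hence each basis vector is supported in one closed class, and $G(b)\in\mathcal A$.

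Apply (R3) to the tight tuple $(G(a),H,G(b),1/\sigma_s(G(awb)))$, with $F$ the sum of the errors in (7), (8) and (11). We obtain $\operatorname{dist}(G(b),\mathcal A)\approx0$. The constants are uniform because there are finitely many choices of $s$ and of the partition.

For words $v$ of length $\ell$, choose a nearest point $\alpha_v\beta_v\in\mathcal A$ measurably. Since $a$ and $b$ have the same law,
$$G(a)\approx\alpha_a\beta_a,\qquad G(b)\approx\alpha_b\beta_b .$$
The matrices $\alpha_a,\alpha_b$ are tight, and by (9) $\alpha_a$ has a tight left inverse. So (7) and (11) also hold with $\beta_a$ in place of $G(a)$.

Now $\beta_aK\approx(\beta_aH\alpha_b)\beta_b$. The maps $y\mapsto y\beta_a$ and $y\mapsto y\beta_b$ are $\ell_1$-isometries, so (11) gives $\|y\beta_aH\alpha_b\|_1\approx\|y\|_1$ uniformly in $y$. A nonnegative square matrix that is an $\ell_1$-isometry is a permutation matrix. By (R3) there is thus a random permutation matrix $\Sigma$ with
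$$\beta_aK\approx\Sigma\beta_b. \tag{12}$$
By (7), with high probability corresponding rows of $\beta_a$ and $\Sigma\beta_b$ lie in the same class.

*Step 5: averaging over the middle word.* Fix $m\ge1$, and let $U(v)=\mathbf 1^{\mathsf T}\beta_vD_m$ be the sum of the rows in class $m$. Then $n_m=U(a)\mathbf 1$ is an integer between $0$ and $N$. By (7) and (12), $U(a)K\approx U(b)$.

Integrating out $w$ gives, entrywise,
$$E[U(a)K\mid a,b]\le U':=U(a)Q^{|w|}G(b)/\chi(a,b).$$
The entries of $U(b)$ lie in $[0,1]$. Hence conditional Jensen gives
$$E\|(U(b)-U')^+\|_1\le E\|(U(b)-U(a)K)^+\|_1\le CR^{-c}.$$
Also $E[U'\mathbf 1]\le E[U(a)\mathbf 1]=E[U(b)\mathbf 1]$. Together these imply $E\|U'-U(b)\|_1\le CR^{-c}$.

Since $0$ is critical, $|w|\ge R/2$, so $\chi\approx1$. Using (6) we conclude that
$$U(b)\approx n_m\pi_mG(b). \tag{13}$$

*Step 6: conclusion.* We have $G(awb)\approx\alpha_a\Sigma\beta_b$. If column $o$ of $\beta_b$ is zero, take $D=0$.

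Otherwise, let $e$ index the unique row of $\Sigma\beta_b$ that charges $o$, and let $m$ be its class. Let $\alpha^{(e)}$ be column $e$ of $\alpha_a$. By (13), column $o$ of $G(awb)$ is $\approx n_m\alpha^{(e)}(\pi_mG(b))_o$.

Take $D$ to be $n_m$ times the projection onto the support of row $e$ of $\beta_a$. With high probability $\alpha_a\beta_aD\Pi=n_m\alpha^{(e)}\pi_m$, so column $o$ of $G(a)DQ^\ell G(b)$ is $\approx$ the same vector. ∎

## 4. Bounds at complex parameters

We now let the parameter be complex, $z\in\mathbb C^d$ with $d=k^2+kq$, keeping the true summand fixed. Cover $\Theta_k$ by finitely many balls $B(\theta_0,r_0)$, with $r_0\le1$, such that (H) applies on a neighbourhood of each closed complex ball $\bar B(\theta_0,10r_0)$. By Cauchy's formula, the suprema of $\|M_z(x)\|$ and of its first derivatives over these balls are integrable in $x$.

Fix a large $n$ and put $J=\lceil\log_2n\rceil$. Let $\mathcal J(\theta)$ consist of $J$ and the critical indices in $[0,J]$. Within each ball, group the parameters $\theta\in\Theta_k$ that have the same set $\mathcal J(\theta)$. Call the closures of these groups *cells*. There are at most $CJ^{2N}$ cells.

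Fix a cell $\mathcal C$ with index set $\mathcal J$, and put $\rho_j=\operatorname{dist}(j,\mathcal J)$. Let $\delta=r_0L_J^{-2}$, and let $\mathcal K$ be the closed $\delta$-neighbourhood of $\mathcal C$ in $\mathbb C^d$. Writing psh for plurisubharmonic, consider the Siciak–Zakharyuta extremal function [18, Ch. 5]
$$V(z)=\sup\{u(z):u\text{ psh on }\mathbb C^d,\ u\le\log^+\|\cdot\|+O(1),\ u\le0\text{ on }\mathcal K\},$$
and put $\Omega_\eta=\{V\le\eta\}$.

The extremal function of a ball $\bar B(\theta,r)$ is $\log^+(\|z-\theta\|/r)$. Hence
$$\log^+\frac{\|z-\theta_0\|}{2r_0}\le V(z)\le\log^+\frac{\|z-\theta\|}{\delta}\qquad(\theta\in\mathcal C).$$
In particular $\Omega_1\subset B(\theta_0,6r_0)$. If $u$ is a competitor in the supremum, so is $u(\cdot+z')-\log(1+\|z'\|/\delta)$. Thus $V$ is $\delta^{-1}$-Lipschitz, and therefore psh.

We use the two-constants inequality. Let $u$ be psh near $\Omega_\eta$, with $u\le A'$ on $\mathcal K$ and $u\le A''$ on $\Omega_\eta$, where $A'<A''$. Then
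$$u\le(1-\tau)A'+\tau A''\quad\text{on }\Omega_{\tau\eta}\qquad(0<\tau<1). \tag{14}$$
Indeed, take $\max\{V,\eta(u-A')/(A''-A')\}$ on $\{V<\eta\}$ and $V$ elsewhere. This function is psh by gluing. It is a competitor, so it is at most $V$.

**Lemma 2.** *There is $\eta\in[(\log n)^{-C},1]$ such that, for all $z\in\Omega_\eta$ and all integers $1\le t\le n$,*
$$\int_{|v|=t}\big(p^*(v)\|M_z(v)\|\big)^{1/2}dv\le n^C .$$

**Proof.** We shrink the neighbourhood one scale at a time, in the spirit of Yomdin's argument for volume growth [22]. For $0\le j\le J$, put
$$F_j(z)=E\|G_z(X_1^{L_j})\|^{1/2}+\|Q_z^{L_j}\|^{1/2}.$$
Then $F_j\ge1$ because of the true summand, and $F_j\le CF_{j-1}^2$.

When $\rho=\rho_j$ is large, use the notation of Lemma 1 and define
$$\Delta_j(z)=\|Q_z^L-Q_z^\ell\|^{1/2}+\sum_{o=1}^NE\prod_{D\in\mathcal D}\big\|\big(G_z(awb)-G_z(a)DQ_z^\ell G_z(b)\big)e_o\big\|^{1/(2|\mathcal D|)} .$$
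Both functions are continuous by dominated convergence. Their logarithms are psh. Indeed, norms of holomorphic maps have psh logarithms, and this property survives products, positive powers, sums and integrals.

A geometric mean lies between the minimum and the maximum of its terms. Together with $\chi\le C_0^2$, this gives
$$F_j\le\Delta_j+CF_i^3,\qquad\Delta_j\le C(F_j+F_i^3). \tag{15}$$

*Bounds on $\mathcal K$.* The norm $\max_o\sum_{o'}\int|M(v)_{oo'}|\,dv$ is submultiplicative under concatenation, and it equals $1$ for $\theta\in\Theta_k$. So if $\|z-\theta\|\le\delta$ and $t\le L_J$,
$$\int_{|v|=t}\|M_z(v)-M_\theta(v)\|\,dv+\|Q_z^t-Q^t\|\le C\big((1+C\delta)^t-1\big)\le C/L_J .$$
Hence $\log F_j\le A_0$ on $\mathcal K$, for a constant $A_0\ge0$.

Since $R\le L_J$, Lemma 1 also shows that the integrands in $\Delta_j(z)$ are $\approx0$ on $\mathcal K$. Their second moments are bounded. So there is $c_2>0$ with
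$$\log\Delta_j\le-c_2\rho_j\quad\text{on }\mathcal K\text{ whenever }\rho_j\text{ is large}. \tag{16}$$

*Induction over scales.* Set $\eta_0=1$ and $\eta_j=\eta_{j-1}e^{-B/(1+\rho_j)}$. We claim that, for suitable constants $A$ and $B$,
$$\log F_j\le A\quad\text{on }\Omega_{\eta_j}\qquad(0\le j\le J). \tag{17}$$

Choose $A\ge A_0+1$ so that (17) holds for $j=0$ and $e^A\ge1+Ce^{3(A_0+1)}$, with $C$ from (15). If (17) holds below $j$, then $\log F_j$ and $\log\Delta_j$ are at most $A_1:=3A+C$ on $\Omega_{\eta_{j-1}}$.

Choose $\rho^*\ge4A_1/c_2$ large enough for (16). Then choose $B\ge\rho^*$ with $e^{-B/(1+\rho^*)}A_1\le1$ and $e^{-Bc_1/3}A\le1$.

If $\rho_j\le\rho^*$, then (14) gives $\log F_j\le A_0+1\le A$ on $\Omega_{\eta_j}$.

Suppose instead that $\rho=\rho_j>\rho^*$, and put $\tau=e^{-B/(1+\rho)}$. Then $(1-\tau)\rho\ge\min(\rho,B)/4\ge\rho^*/4$. By (14) and (16),
$$\log\Delta_j\le A_1-c_2\rho^*/4\le0\quad\text{on }\Omega_{\eta_j}.$$
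For $i<j'\le j$ we have $\rho_{j'}\le2\rho$, so $\eta_j/\eta_i\le e^{-Bc_1/3}$. By (14), $\log F_i\le A_0+1$ on $\Omega_{\eta_j}$. Now (15) proves (17).

Take $\eta=\eta_J$. Since $|\mathcal J|\le2N+2$,
$$\log(1/\eta)=B\sum_{j=1}^J\frac1{1+\rho_j}\le C\log J .$$

*General lengths.* The density $p^*$ is the average of the densities started from $\mu(Q^*)^m$, for $0\le m<h_0$. Under each of these, the chain enters the support of $\mu$ at a deterministic time less than $h_0$. Its conditional law at that time is at most $C_0^2\mu$.

Split $v$ into this initial piece, at most $J+1$ pieces of distinct lengths $L_j$, and a last piece shorter than $h$. By (17), each piece contributes a bounded factor to the integral. The product is at most $C^{J+3}\le n^{C'}$. ∎

## 5. Proof of Theorem B

The next lemma uses the standard $\bar\partial$-proof of the Bernstein–Walsh–Siciak theorem, with the constants tracked.

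**Lemma 3.** *Let $0<\eta\le1$ and let $\kappa\ge1$ be an integer. There are points $\theta_1,\dots,\theta_m\in\mathcal C$, with $m\le(\kappa+3)^d$, such that every $f$ holomorphic on $B(\theta_0,10r_0)$ satisfies*
$$\sup_{\mathcal C}|f|\le\sum_{i=1}^m|f(\theta_i)|+Cm(\eta\delta)^{-C}e^{-\kappa\eta/2}\Big(\int_{\Omega_\eta}|f|^{1/2}\Big)^2 .$$

**Proof.** Since $V$ is $\delta^{-1}$-Lipschitz, there is a smooth cutoff $\psi$ that equals $1$ on $\Omega_{\eta/2}$, is supported in $\Omega_{3\eta/4}$, and has $\|\nabla\psi\|\le C/(\eta\delta)$. Put $S=\sup_{\Omega_{3\eta/4}}|f|$.

Hörmander's theorem [16, Thm 4.4.2] says the following. If $\phi$ is psh on $\mathbb C^d$ and $\omega$ is a $\bar\partial$-closed $(0,1)$-form with $\int|\omega|^2e^{-\phi}<\infty$, then $\bar\partial u=\omega$ has a solution with
$$\int|u|^2e^{-\phi}(1+\|z\|^2)^{-2}\le\int|\omega|^2e^{-\phi}.$$
Take $\phi=2\kappa V$ and $\omega=f\,\bar\partial\psi$. The right side is then at most $C(\eta\delta)^{-2}e^{-\kappa\eta}S^2$.

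The function $g=\psi f-u$ is entire, and $\int|g|^2(1+\|z\|)^{-2\kappa-4}<\infty$. So $g$ is a polynomial of degree at most $\kappa+2$.

For $\theta\in\mathcal C$, on the ball $B(\theta,\delta)$ we have $V=0$, and $u=f-g$ is holomorphic. The sub-mean value inequality gives
$$\sup_{\mathcal C}|f-g|\le C(\eta\delta)^{-d-1}e^{-\kappa\eta/2}S .$$
The same inequality for $|f|^{1/2}$, on balls of radius $\eta\delta/4$, gives $S^{1/2}\le C(\eta\delta)^{-2d}\int_{\Omega_\eta}|f|^{1/2}$.

The restrictions to $\mathcal C$ of polynomials of degree at most $\kappa+2$ form a space of dimension $m\le(\kappa+3)^d$. Choose $\theta_1,\dots,\theta_m\in\mathcal C$ to maximize the modulus of the evaluation determinant of a basis (Fekete points). Cramer's rule gives $\sup_{\mathcal C}|g|\le\sum_i|g(\theta_i)|$ for every such polynomial. Combining the three bounds proves the lemma. ∎

**Proof of Theorem B.** In each cell, apply Lemma 3 to $f(z)=\bar p_z(X_1^t)/p^*(X_1^t)$, with $\eta$ from Lemma 2 and $\kappa=\lceil C_1\eta^{-1}\log n\rceil$.

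Lemma 2 and Fubini's theorem give $E^*\int_{\Omega_\eta}|f|^{1/2}\le n^C$. If $C_1$ is large, the remainder $\varepsilon$ in Lemma 3 therefore satisfies $E^*\varepsilon^{1/2}\le n^{-5}$. With probability at least $1-n^{-2}$, the remainders for all cells and all $t\le n$ are then at most $1/k$.

Let $\mathcal N_n$ be the union over the cells of the points $\theta_i$. It has at most $(\log n)^C$ elements, and (2) follows.

Each ratio $\bar p_\theta(X_1^t)/p^*(X_1^t)$ is a nonnegative supermartingale starting at $1$. By the maximal inequality, the sum of these ratios over $\mathcal N_n$ ever exceeds $|\mathcal N_n|(\log n)^2$ with probability at most $(\log n)^{-2}$. Borel–Cantelli along $n=2^m$ gives (3). ∎

## 6. Underestimation, and proof of Corollary C

From now on we drop the true summand. The next fact is classical in the usual settings (see [7, 10]). We include a proof under our assumptions.

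**Lemma 4.** *If $k<k_0$, then for some $c>0$, almost surely $\hat p_k(X_1^n)\le e^{-cn}p^*(X_1^n)$ for all large $n$.*

**Proof.** Put $H_t(z)=\int_{|v|=t}(p^*(v)\|M_z(v)\|)^{1/2}dv$. The stationary law of $Q^*$ is positive, so $H_{t+t'}\le C_*H_tH_{t'}$ for a constant $C_*$.

Fix $\theta\in\Theta_k$. Its hidden chain almost surely enters a closed irreducible class. The stationary observation law of each such class is ergodic, and it differs from $P^*$ because $k<k_0$. By the ergodic theorem, the process with densities $\bar p_\theta$ is singular to $P^*$. Their Hellinger affinities therefore tend to zero, and so $H_t(\theta)\to0$.

Choose $t$ with $C_*H_t(\theta)<1/2$. This inequality persists on a complex ball about $\theta$, and on that ball $H_n\le Ce^{-cn}$. The sub-mean value inequality gives
$$E^*\sup_z|\bar p_z(X_1^n)/p^*(X_1^n)|^{1/2}\le Ce^{-cn},$$
where the supremum is over the ball of half the radius. Compactness, Markov's inequality and Borel–Cantelli finish the proof. ∎

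**Proof of Corollary C.** Since $\hat p_{k_0}\ge p^*$, consistency follows from Lemma 4 and (3).

For sharpness, take case (F) with independent uniform $X_t\in\{-1,1\}$. Put $T_n=\sum_{t\le n}X_t$ and $S_n=\sum_{t<n}X_tX_{t+1}$. The two-state model contains the Markov chain with transition probabilities $\frac12(1+x'T_n/n+xx'S_n/n)$ from $x$ to $x'$. Taylor expansion gives, almost surely,
$$\log\frac{\hat p_2}{p^*}\ge\frac{T_n^2+S_n^2}{2n}-O(1),\qquad\log\frac{\hat p_1}{p^*}=\frac{T_n^2}{2n}+o(1).$$
The products $X_tX_{t+1}$ are independent signs, so $\limsup S_n^2/(2n\log\log n)=1$. With an increment $c\log\log n$ and $c<1$, order two therefore beats order one infinitely often. ∎

## 7. Large orders, and proof of Theorem A

Assume (F) or (E). By Corollary C, it suffices to find a constant $K$ such that, almost surely, all orders $k>K$ eventually lose to $k_0$ simultaneously. In this section constants do not depend on $k$.

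### 7.1 A uniform Laplace inequality

Give the rows of $Q$ independent Dirichlet$(\frac12,\dots,\frac12)$ priors. Give the $\gamma_i$ independent priors $\varpi$, chosen as follows.

* In case (F), $\varpi$ is Dirichlet$(\frac12,\dots,\frac12)$.
* In case (E), $\varpi$ is uniform on a compact convex neighbourhood $\Gamma'$ of $\Gamma$ inside the interior of the natural parameter space.

Let $m_k$ be the resulting mixture of the densities $\bar p_\theta$. The following mixture inequality is of the type used in [7, 20, 10, 3].

**Lemma 5.** *There is $K_0$ such that, whenever $\min(k,n)\ge K_0$,*
$$\hat p_k(x_1^n)\le n^{d_k/2}\min(k,n)^{-k^2/3}\,m_k(x_1^n).$$

**Proof.** Consider at most $n$ draws from $k$ categories. By [6], the ratio of the maximized likelihood to the Dirichlet$(\frac12)$ mixture is at most
$$\frac{\Gamma(n+k/2)\,\Gamma(1/2)}{\Gamma(n+1/2)\,\Gamma(k/2)}\le\Big(\frac{Cn}{\min(k,n)}\Big)^{(k-1)/2},$$
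where $\Gamma(\cdot)$ is Euler's function.

For at most $n$ emissions from one state, the corresponding ratio is at most $Cn^{q/2}$. In case (F) this is the bound just quoted. In case (E), average the log-likelihood over the ball of radius $n^{-1/2}$ about any $\gamma\in\Gamma$. The linear term averages to zero and the quadratic remainder is bounded, so Jensen's inequality gives the claim.

Apply these bounds to each hidden path and sum over paths. This gives
$$\hat p_k\le k\Big(\frac{Cn}{\min(k,n)}\Big)^{k(k-1)/2}(Cn^{q/2})^k\,m_k,$$
which implies the lemma. ∎

For moderately large $k$, Lemma 5 falls short of BIC by a fixed power of $n$. We gain that power by showing that $m_k$ gives very little mass to typical data. Prior mass near the truth plays a related role in [21, 12].

### 7.2 Typical data

Choose a function $g$ with values in $[0,1]$ as follows. In case (F), $g$ is the indicator of one letter. In case (E), $g$ is a strictly increasing function of the first coordinate $T_1$ of $T$. Put $b(\gamma)=\int gf_\gamma$.

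Under $\varpi$, the variable $b(\gamma)$ has a density in $L^{3/2}$. In case (F) its law is Beta$(\frac12,\frac q2)$. In case (E) its density is bounded, because $\partial b/\partial\gamma_1=\operatorname{Cov}_\gamma(g,T_1)\ge c$ on the convex set $\Gamma'$.

For a parameter $\theta$, put $b=(b(\gamma_i))_{i\le k}$, $B=\operatorname{diag}(b)$ and $r_j=(BQ)^j\mathbf 1$. Fix an integer $I\ge2$, and let $n'=n-I$ and $\delta=n^{-1/4}$. For $1\le j\le I$, define
$$S_j=\frac1{n'}\sum_{t\le n'}g(X_t)\cdots g(X_{t+j-1}),\qquad s_j=E^*S_j,$$
and let $\mathcal T_n$ be the event that $|S_j-s_j|\le\delta/2$ for all $j\le I$.

Let $\nu$ be the empirical law of the hidden states $Z_1,\dots,Z_{n'}$. Under any $k$-state HMM, with probability at least $1-C_Ike^{-c_In^{1/3}}$,
$$\|\nu Q-\nu\|_\infty\le n^{-1/3},\qquad|S_j-\nu r_j|\le n^{-1/3}\quad(j\le I). \tag{18}$$
The first bound is Azuma's inequality for the martingale differences $1\{Z_{t+1}=i\}-Q_{Z_t,i}$. For the second, the variables $g(X_t)\cdots g(X_{t+j-1})-r_j(Z_t)$ are bounded martingale differences along each residue class of $t$ modulo $j$. No mixing is used.

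For the true model, (18) and irreducibility put $\nu$ within $Cn^{-1/3}$ of the stationary law. So $\mathcal T_n$ holds eventually, almost surely.

For a general model and large $n$, (18) and $\mathcal T_n$ together force $(Q,b)$ into the set
$$\mathcal U=\big\{(Q,b):\text{ some probability vector }\nu\text{ has }\|\nu Q-\nu\|_\infty\le\delta\text{ and }\max_{j\le I}|\nu r_j-s_j|\le\delta\big\}.$$
Here $Q$ is stochastic and $b\in[0,1]^k$.

**Lemma 6.** *If $k\ge8I^2$, the Lebesgue measure of $\mathcal U$ is at most $k^{Ck^2}\delta^{(I-1)/2}$, where $C$ is an absolute constant.*

**Proof.** Independently choose $\nu$ uniform on the simplex $\Delta$, $b$ uniform on $[0,1]^k$, and $Q=k^{-1}\mathbf 1\mathbf 1^{\mathsf T}+W$, where the rows of $W$ are independent standard Gaussian vectors in $\mathbf 1^\perp$. Let $\mathcal E$ be the event that the inequalities defining $\mathcal U$ hold for this $\nu$ with tolerance $2\delta$.

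On stochastic matrices the Gaussian density is at least $e^{-Ck^2}$. If $\nu_0$ witnesses $(Q,b)\in\mathcal U$, then $\mathcal E$ holds for every $\nu\in(1-\delta)\nu_0+\delta\Delta$. Therefore
$$\operatorname{Leb}(\mathcal U)\le e^{Ck^2}\delta^{-(k-1)}\Pr(\mathcal E). \tag{19}$$

Given $(\nu,b)$, the vector $\nu W$ is an isotropic Gaussian in $\mathbf 1^\perp$ with variance at least $1/k$ in each direction. Hence
$$\Pr(\|\nu Q-\nu\|_\infty\le2\delta\mid\nu,b)\le(2k\delta)^{k-1}. \tag{20}$$

Put $\epsilon=\delta^{1/(4I)}$. Call $(\nu,b)$ *good* if the following three conditions hold:

* more than $k/2$ of the $\nu_i$ are at least $\epsilon$;
* more than $k/2$ of the $b_i$ are at least $\epsilon$;
* $\sigma:=\min_t\|(\nu_i(b_i-t))_i\|\ge\epsilon^2$.

The first two fail with probability at most $k^{Ck}\epsilon^{k/2}$. If the first holds and the third fails, then the $b_i$ with $\nu_i\ge\epsilon$ all lie within $2\epsilon$ of one another. This has probability at most $4^k\epsilon^{k/2-1}$. So $(\nu,b)$ is bad with probability at most $k^{Ck}\epsilon^{k/4}$.

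Condition on a good pair $(\nu,b)$ and on $\nu Q$. Let $P_\nu$ be the orthogonal projection onto $\nu^\perp$. Then $P_\nu W$ is still a standard Gaussian linear map from $\mathbf 1^\perp$ to $\nu^\perp$.

Reveal $Qr_1,Qr_2,\dots$ in turn, and put $a_j=\operatorname{dist}(r_j,\operatorname{span}(r_0,\dots,r_{j-1}))$. Since $r_0=\mathbf 1$ and $r_1=b$, we have $a_1\ge\sigma\ge\epsilon^2$. Given what was revealed before $Qr_j$,
$$r_{j+1}=BQr_j=(\text{a known vector})+a_jB\xi_j,$$
where $\xi_j$ is a fresh standard Gaussian vector in $\nu^\perp$. This has two consequences.

First, for $j<I$, compose $BP_\nu$ with the projection orthogonal to $r_0,\dots,r_j$. By interlacing, the result has at least $k/2-I-1\ge k/4$ singular values that are at least $\epsilon$. So the conditional probability of $a_{j+1}<\epsilon^2a_j$ is at most $\epsilon^{k/4}$.

Second, $\nu r_{j+1}$ is conditionally Gaussian with standard deviation $a_j\sigma$. If $j<I$ and $a_j\ge\epsilon^{2j}$, this is at least $\epsilon^{2I}=\delta^{1/2}$. In that case $|\nu r_{j+1}-s_{j+1}|\le2\delta$ has conditional probability at most $2\delta^{1/2}$.

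Combining these bounds with (20),
$$\Pr(\mathcal E)\le(2k\delta)^{k-1}\Big[(k^{Ck}+I)\epsilon^{k/4}+(2\delta^{1/2})^{I-1}\Big].$$
Since $k\ge8I^2$, we have $\epsilon^{k/4}\le\delta^{I/2}$. Now (19) proves the lemma. ∎

The prior density of $(Q,b)$ has $L^{3/2}$ norm at most $k^{Ck^2}$. For the rows of $Q$ this follows from the Dirichlet integral $\int_\Delta\prod_ix_i^{-3/4}dx=\Gamma(1/4)^k/\Gamma(k/4)$. By Hölder's inequality, Lemma 6 and (18), for $k\ge8I^2$ and large $n$,
$$m_k(\mathcal T_n)\le k^{C_2k^2}n^{-(I-1)/24}+C_Ike^{-c_In^{1/3}}, \tag{21}$$
where $C_2$ does not depend on $I$.

### 7.3 Proof of Theorem A

Put $A=d_{k_0}/2+3$. Choose $I$ with $(I-1)/24\ge3AC_2+A$, and let $K=\max(K_0,8I^2,k_0)$.

Let $\mathcal O_{n,k}$ be the event that order $k$ scores at least as well as $k_0$ in (1). On this event $\hat p_k\ge n^{(d_k-d_{k_0})/2}p^*$. For $k>K$ and large $n$, Lemma 5 therefore gives
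$$P^*(\mathcal O_{n,k}\cap\mathcal T_n)\le n^{A-3}\min(k,n)^{-k^2/3}\,m_k(\mathcal T_n).$$
We bound the right side in three ranges.

* If $K<k\le n$ and $k^{k^2}\ge n^{3A}$, it is at most $n^{-3}$.
* If $K<k\le n$ and $k^{k^2}<n^{3A}$, then (21) gives $m_k(\mathcal T_n)\le2n^{-A}$, so it is at most $2n^{-3}$.
* The terms with $k>n$ sum to at most $n^{A-3}\sum_{k>n}n^{-k^2/3}=O(n^{-2})$.

Hence $P^*\big(\mathcal T_n\cap\bigcup_{k>K}\mathcal O_{n,k}\big)=O(n^{-2})$. Since $\mathcal T_n$ holds eventually, Borel–Cantelli shows that almost surely, for all large $n$, every order $k>K$ loses to $k_0$. Lemma 4 and Theorem B exclude the remaining orders $k\ne k_0$. ∎
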